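\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ka}{K\"{a}hler}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{corollary}[theorem]{Corollary}
  \newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\begin{document}

\title[General Fano complete intersections]{K\"{a}hler-Einstein metrics on general Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

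\begin{abstract}
We prove that a general Fano complete intersection of any multidegree, other than a linear space or a quadric, is K-stable and so carries a unique \ka-Einstein metric. This answers a problem of Xu and Zhuang. The theorem extends to a large class of smooth weighted complete intersections. We also give a necessary and sufficient numerical condition for a general diagonal weighted complete intersection to be K-semistable, and we determine the admissible cone angles along a general simple normal crossing divisor.
\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold admits a \ka-Einstein metric exactly when it is K-polystable, but this condition is hard to check even for the most classical varieties. A general Fano hypersurface of degree at least three is K-stable because the Fermat hypersurface is \cite{Ti} \cite{AGP} \cite{Z2}, and every smooth one is K-stable when the index is small \cite{F2} \cite{AZ1} \cite{AZ2}. In higher codimension there are results for intersections of two quadrics and some other diagonal intersections of equal degrees \cite{AGP}, for index one in large dimension \cite{Z1}, and for a further class in \cite{Hu}. When the degrees are coprime, a diagonal complete intersection loses the symmetries of the Fermat hypersurface. The K-stability of a general complete intersection of arbitrary multidegree is posed as an open problem by Xu-Zhuang \cite[Section 2.1]{XZ2}.

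We approach this problem through cone angles. Following Li-Sun \cite{LS} and Song-Wang \cite{SW}, Lin-Shen \cite{LSh} produced conical \ka-Einstein metrics along a simple normal crossing divisor by interpolating the twisted Ding functionals between two choices of the angles. They start from a smooth \ka-Einstein metric. Here we interpolate all the angles in order to produce one.

Throughout, $X\subset\PP(a_{1},\cdots,a_{m})$ is a weighted complete intersection of degrees $d_{1},\cdots,d_{k}\geq2$, with $d_{j}\neq a_{i}$ for all $i,j$. Its dimension and index are
$$n=m-k-1,\qquad I=\sum_{i}a_{i}-\sum_{j}d_{j}.$$
We call $X$ \emph{smooth} if its affine cone is nonsingular away from the vertex and $\C^{*}$ acts freely there. This is the usual notion of a smooth well formed complete intersection. \emph{General} always refers to a nonempty Zariski open set of equations. Our main result is the following.

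\begin{theorem}\label{mainthm}
(1) If $k+2\leq\sum_{j}d_{j}\leq n+k$, then a general complete intersection of degrees $d_{1},\cdots,d_{k}$ in $\PP^{n+k}$ is K-stable. Hence it admits a unique \ka-Einstein metric.

(2) The same conclusion holds for a general $X\subset\PP(a_{1},\cdots,a_{m})$ with $k\geq1$ and $I>0$, provided that it is smooth, is not a quadric hypersurface, and satisfies:
\begin{itemize}
\item[(H)] for each integer $q>1$ there is an injective map $\iota_{q}$ from $\{i:q\mid a_{i}\}$ to $\{1,\cdots,k\}$ such that $a_{i}\mid d_{\iota_{q}(i)}$.
\end{itemize}
Condition (H) is automatic if any two weights are coprime or one of them divides the other, for instance if all the weights are prime powers.
\end{theorem}

The proof treats equations and boundary divisors on the same footing. An equation behaves like a divisor whose cone angle is the smallest one allowed. If a variable occurs in a single equation, and there as a pure power, then it can be removed by a cyclic quotient, and that equation becomes a divisor with a larger angle. We encode the angles by a transportation polytope. At each vertex of this polytope some variable can be removed, and interpolation passes from the vertices to the whole polytope. This induction gives a sharp criterion. Call a polynomial of degree $d_{j}$ \emph{diagonal} if it has the form $\sum_{a_{i}\mid d_{j}}c_{ij}x_{i}^{d_{j}/a_{i}}$.

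\begin{theorem}\label{thm-criterion}
Suppose that $n\geq1$, that $I>0$, and that each degree is divisible by some weight. Put $\sigma=I/(n+1)$. General diagonal equations define a K-semistable Fano cone if and only if
\begin{equation}\label{eq:lich}
a_{i}\geq\sigma\quad\text{for all }i,
\end{equation}
and, for every $J\subset\{1,\cdots,k\}$,
\begin{equation}\label{eq:hall}
\sum_{j\in J}(d_{j}-\sigma)\leq\sum_{i\in N(J)}(a_{i}-\sigma),
\end{equation}
where $N(J)$ is the set of $i$ such that $a_{i}\mid d_{j}$ for some $j\in J$. In that case general equations of these degrees also define a K-semistable Fano cone.
\end{theorem}

Inequality \eqref{eq:lich} is the Lichnerowicz obstruction of \cite{GMSY}. If every weight divides every degree, then \eqref{eq:hall} follows from \eqref{eq:lich}, so there is no other obstruction. For $k=1$ this case is due to Liu-Sano-Tasin \cite{LST}, who use Fujita's theorem on hyperplane arrangements \cite{F3}; see also Sano-Tasin \cite{ST}. The same induction describes conical metrics.

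\begin{theorem}\label{thm-conic}
Let $X$ be a general complete intersection as in Theorem \ref{mainthm}(1), and let $D_{r}\in|\mathcal{O}_{X}(e_{r})|$, $r=1,\cdots,s$, be general. Let $\beta_{r}\in(0,1]$ be rational numbers with $\mu:=I-\sum_{r}(1-\beta_{r})e_{r}>0$. Then $(X,\sum_{r}(1-\beta_{r})D_{r})$ is K-semistable if and only if
\begin{equation}\label{eq:angles}
(n+1)\beta_{r}e_{r}\geq\mu\quad\text{for all }r.
\end{equation}
If all these inequalities are strict, the pair is K-stable and admits a conical \ka-Einstein metric with angle $2\pi\beta_{r}$ along $D_{r}$. The criterion \eqref{eq:angles} also holds when $X$ is $\PP^{n}$ or a smooth quadric and $n\geq2$.
\end{theorem}

\begin{remark}
Several ingredients come from earlier work. Cyclic covers were used to construct \ka-Einstein metrics in \cite{AGP} \cite{De}. Interpolation up to the angle at which a pair degenerates to a cone goes back to \cite{LS}, and Liu-Wang \cite{LW} combine it with double covers to treat Gushel-Mukai manifolds. The polytope \eqref{eq:angles} was studied on $\PP^{n}$ by C. Zhou \cite{Zh}, who relates it to the K-semistability of complete intersections. Lemma \ref{lem-adjunction} is a form of the Abban-Zhuang estimate \cite{AZ1}. What we add is the induction over the transportation polytope, which removes any need for equal degrees, and the passage to K-stability in Section \ref{sec-stable}.
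\end{remark}

\section{Basic setting, normalized volumes and interpolation}

We first state the results that we quote. Let $(X,\Delta)$ be a log Fano pair with $-K_{X}-\Delta\sim_{\Q}\mu L$ and $L$ ample. For a divisorial valuation $v$ put
\begin{equation}\label{eq:Phi}
S(v)=\frac{1}{L^{n}}\int_{0}^{\infty}\vol(L-tv)\,dt,\qquad
\Phi_{\Delta}(v)=A_{X,\Delta}(v)-\mu S(v),
\end{equation}
where $A_{X,\Delta}$ is the log discrepancy. Write $\delta(X,L)=\inf_{v}A_{X}(v)/S(v)$.
\begin{itemize}
\item[(K1)] The pair is K-semistable if and only if $\Phi_{\Delta}\geq0$, and K-stable if and only if $\Phi_{\Delta}(v)>0$ for all $v$ \cite{F1} \cite{Li1} \cite{BX}. For $\Delta=0$, K-stability is equivalent to $\delta(X,L)>\mu$ \cite{LXZ}.
\item[(K2)] A K-polystable pair has reductive automorphism group \cite{ABHX}. It is K-stable exactly when this group is finite \cite{BX}. K-stability is Zariski open in $\Q$-Gorenstein families \cite{BL2} \cite{LXZ}.
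\item[(K3)] A finite Galois crepant cover of a K-polystable pair is K-polystable \cite{LZ} \cite{Z2}.
\item[(K4)] A K-stable pair has a unique weak \ka-Einstein metric \cite{LTW} \cite{LXZ}. If the pair is log smooth, this metric is conical along $\Delta$ \cite{GP}.
\end{itemize}

It is convenient to run the induction on affine cones. For a klt singularity $o\in(Y,\Delta)$ of dimension $N$ and a valuation $v$ centered at $o$, the normalized volume is $\nvol(v)=A_{Y,\Delta}(v)^{N}\vol(v)$ \cite{Li2}. Its infimum is denoted by $\nvol(Y,\Delta)$.
\begin{itemize}
\item[(V1)] The infimum is attained by a quasi-monomial valuation, unique up to scaling \cite{Bl} \cite{Xu} \cite{XZ1}.
\item[(V2)] Under a finite Galois crepant cover of klt germs, $\nvol(Y,\Delta)$ is multiplied by the degree \cite{XZ1}.
\item[(V3)] In a $\Q$-Gorenstein family of klt singularities over a smooth base, $\nvol(Y,\Delta)$ is lower semicontinuous and constructible \cite{BL1} \cite{Xu}.
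\end{itemize}

Our cones have the form
\begin{equation}\label{eq:cone}
Y=\{f_{j}=0,\ j\in J_{0}\}\subset\C^{m},\qquad\Delta=\sum_{j\in J_{1}}c_{j}\dv f_{j},
\end{equation}
where $f_{j}$ is weighted homogeneous of degree $d_{j}$ and $c_{j}\in\Q_{\geq0}$. Terms with $c_{j}=0$ are omitted. If $Y$ is a normal complete intersection, the grading defines a valuation $\wt$ centered at the vertex, and
\begin{equation}\label{eq:wt}
A_{Y,\Delta}(\wt)=\sum_{i}a_{i}-\sum_{j\in J_{0}}d_{j}-\sum_{j\in J_{1}}c_{j}d_{j},\qquad
\vol(\wt)=\frac{\prod_{j\in J_{0}}d_{j}}{\prod_{i}a_{i}}.
\end{equation}

\begin{definition}
The pair \eqref{eq:cone} is \emph{semistable} if $Y$ is a normal complete intersection of dimension $N\geq1$, no $f_{j}$ with $c_{j}>0$ vanishes identically on $Y$, the pair is klt, and $\wt$ minimizes the normalized volume. Its \emph{slope} is $A_{Y,\Delta}(\wt)/N$.
\end{definition}

By \cite{Li1} \cite{LX}, a klt cone with $N\geq2$ is semistable if and only if the log Fano pair $(Y\setminus\{o\})/\C^{*}$ is K-semistable. Here the boundary consists of the image of $\Delta$ and the orbifold divisor. This is the meaning of a K-semistable Fano cone in Theorem \ref{thm-criterion}.

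Four standard operations preserve semistability. The first is the interpolation of \cite{LS} \cite{LSh}, written in terms of valuations.

\begin{lemma}\label{lem-interp}
If $(Y,\Delta_{0})$ and $(Y,\Delta_{1})$ are semistable, so is $(Y,\Delta_{t})$, where $\Delta_{t}=(1-t)\Delta_{0}+t\Delta_{1}$ and $t\in[0,1]\cap\Q$.
\end{lemma}
\begin{proof}
The pair is klt. For each $v$ with finite log discrepancy, the difference $A_{Y,\Delta_{t}}(v)\vol(v)^{1/N}-A_{Y,\Delta_{t}}(\wt)\vol(\wt)^{1/N}$ is affine in $t$ and nonnegative at both ends.
\end{proof}

\begin{lemma}\label{lem-open}
Fix the weights, the degrees and the coefficients $c_{j}$. Then semistability is a Zariski open condition on the polynomials $f_{j}$.
\end{lemma}
\begin{proof}
Being a normal complete intersection with a well defined klt boundary is an open condition. On this open set we have a $\Q$-Gorenstein family of klt singularities, and $\nvol(\wt)$ is constant by \eqref{eq:wt}. By (V3), the locus where $\nvol(Y,\Delta)$ reaches this upper bound is open.
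\end{proof}

\begin{lemma}\label{lem-product}
Let $(Y,\Delta)$ be semistable of slope $\sigma$, and let $t$ be a new variable of weight $d\geq\sigma$. Then $(Y\times\C,\Delta+(1-\frac{\sigma}{d})\dv t)$ is semistable of slope $\sigma$.
\end{lemma}
\begin{proof}
The pair is klt. By (V1), its minimizer $v$ is invariant under rescaling of $t$. Hence $v(\sum g_{l}t^{l})=\min_{l}(v_{0}(g_{l})+l\tau)$, where $v_{0}$ is the restriction of $v$ to $Y$ and $\tau=v(t)>0$. Put $A_{0}=A_{Y,\Delta}(v_{0})$ and $\beta=\sigma/d$. Then $v$ has log discrepancy $A_{0}+\beta\tau$ and volume $\vol(v_{0})/\tau$. The inequality of arithmetic and geometric means gives
$$\nvol(v)\geq\frac{(N+1)^{N+1}}{N^{N}}\,\beta\,\nvol(v_{0})\geq\frac{(N+1)^{N+1}}{N^{N}}\,\beta\,\nvol(Y,\Delta).$$
For the grading we have $\beta\tau=\sigma=A_{0}/N$, so it attains the right hand side.
\end{proof}

\begin{lemma}\label{lem-cover}
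Let $g$ be homogeneous of degree divisible by $e\geq2$. If $(Y,\Delta+(1-\frac{1}{e})\dv g)$ is semistable, then $\{y^{e}+g=0\}\subset Y\times\C$, with the pull-back of $\Delta$, is semistable of the same slope.
\end{lemma}
\begin{proof}
The pair is klt and $1-\frac1e\geq\frac12$, so $\dv g$ is reduced. Hence the cover is normal. It is Galois and crepant, and therefore klt. By \eqref{eq:wt}, $A(\wt)$ is unchanged and $\vol(\wt)$ is multiplied by $e$. Now apply (V2).
\end{proof}

\section{Elimination of variables and K-semistability}

We now set up the induction. The data consist of weights $a_{i}$ indexed by a nonempty set $V$, degrees $d_{j}$ indexed by $J_{0}\sqcup J_{1}$, a rational number $\sigma>0$, and rational numbers $b_{j}\in[\sigma,d_{j}]$. For $j\in J_{0}$ we require
\begin{equation}\label{eq:hard}
b_{j}=\sigma<d_{j},\qquad d_{j}\neq a_{i}\quad\text{for all }i\in V.
\end{equation}
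For $j\in J_{1}$ we allow $d_{j}$ to equal a weight. Polynomials $f_{j}$ then determine
\begin{equation}\label{eq:pair}
Y=\{f_{j}=0,\ j\in J_{0}\},\qquad\Delta=\sum_{j\in J_{1}}\Big(1-\frac{b_{j}}{d_{j}}\Big)\dv f_{j}.
\end{equation}
Thus the cone angle along $\dv f_{j}$ is $2\pi b_{j}/d_{j}$.

\begin{definition}
A \emph{flow} for these data is a family of numbers $p_{ij}\geq0$, vanishing unless $a_{i}\mid d_{j}$, such that
\begin{equation}\label{eq:flow}
\sum_{j}p_{ij}=a_{i}-\sigma,\qquad\sum_{i}p_{ij}=d_{j}-b_{j}.
\end{equation}
\end{definition}

If a flow exists, summing \eqref{eq:flow} and using \eqref{eq:wt} shows that \eqref{eq:pair} has slope $\sigma$. The following theorem drives the whole paper.

\begin{theorem}\label{thm-flow}
If the data admit a flow, then \eqref{eq:pair} is semistable for general diagonal polynomials $f_{j}$. It is also semistable for general polynomials of the given degrees.
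\end{theorem}

We need two lemmas. The first describes how adding a variable changes one cone angle.

\begin{lemma}\label{lem-add}
Let $g$ be homogeneous of degree $d$, let $b'\leq d$, and suppose that $(Y,\Delta+(1-\frac{b'}{d})\dv g)$ is semistable of slope $\sigma$. Let $y$ be a new variable whose weight $a\geq\sigma$ divides $d$.
\begin{enumerate}
\item If $b'=a<d$, then $(\{y^{d/a}+g=0\},\Delta)$ is semistable of slope $\sigma$.
\item If $b:=b'-(a-\sigma)\geq\sigma$, then $(Y\times\C,\Delta+(1-\frac{b}{d})\dv(y^{d/a}+g))$ is semistable of slope $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Lemma \ref{lem-cover}. For (2), let $t$ be a variable of weight $d$ and consider
$$P(u,w)=\Big(Y\times\C,\ \Delta+\big(1-\tfrac{u}{d}\big)\dv t+\big(1-\tfrac{w}{d}\big)\dv(t+g)\Big).$$
In $P(\sigma,b')$ replace $t+g$ by $\lambda t+g$. For $\lambda=0$ the pair is semistable by Lemma \ref{lem-product}. For every $\lambda\neq0$ it is isomorphic to $P(\sigma,b')$. So $P(\sigma,b')$ is semistable by Lemma \ref{lem-open}.

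The graded automorphism $t\mapsto-t-g$ exchanges the two divisors, so $P(b',\sigma)$ is semistable as well. Since $a,b\geq\sigma$ and $a+b=\sigma+b'$, the point $(a,b)$ lies on the segment from $(\sigma,b')$ to $(b',\sigma)$. By Lemma \ref{lem-interp}, $P(a,b)$ is semistable. If $a=d$ this is the assertion. Otherwise apply Lemma \ref{lem-cover} to the cover $t=y^{d/a}$.
\end{proof}

Next we let the angles vary. Keep $\sigma$ fixed, and let $\mathcal{F}$ be the set of all $(p_{ij})\geq0$, vanishing unless $a_{i}\mid d_{j}$, such that
$$\sum_{j}p_{ij}=a_{i}-\sigma,\qquad\sum_{i}p_{ij}\leq d_{j}-\sigma,$$
with equality in the second relation for $j\in J_{0}$. This is a bounded rational polytope. Each point of $\mathcal{F}$ is a flow for the numbers $b_{j}=d_{j}-\sum_{i}p_{ij}\in[\sigma,d_{j}]$.

\begin{lemma}\label{lem-vertex}
Suppose that $a_{i}>\sigma$ for all $i$, and let $p$ be a vertex of $\mathcal{F}$. Then for some $i$ there is exactly one $j$ with $p_{ij}>0$.
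\end{lemma}
\begin{proof}
Join $i$ to $j$ by an edge when $p_{ij}>0$. Every $i$ lies on an edge. Suppose that every $i$ lies on at least two. Then each edge satisfies
$$p_{ij}<a_{i}-\sigma\leq d_{j}-\sigma.$$
Hence an index $j$ on exactly one edge has $\sum_{i}p_{ij}<d_{j}-\sigma$. The graph therefore contains either a cycle or a path whose two ends are such indices $j$. Add $\epsilon$ and $-\epsilon$ alternately along this cycle or path. For small $\epsilon$ of either sign we remain in $\mathcal{F}$, so $p$ is not a vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
By Lemma \ref{lem-open} it suffices to find one semistable choice of diagonal polynomials. We use induction on $|V|$.

First note that a flow forces $|V|>|J_{0}|$. Indeed, for $j\in J_{0}$, \eqref{eq:hard} gives $a_{i}<d_{j}$ whenever $p_{ij}>0$. Hence $\sum_{a_{i}>\sigma}p_{ij}/(a_{i}-\sigma)>1$, and we sum over $j\in J_{0}$. In particular, if $|V|=1$ then $J_{0}$ is empty. The pair is then $(\C,(1-\frac{\sigma}{a_{1}})\{0\})$, which is semistable.

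Let $|V|\geq2$. If some $a_{i}=\sigma$, the data with $i$ deleted still admit a flow. We take polynomials independent of $x_{i}$ and conclude by induction and Lemma \ref{lem-product}. So assume that all $a_{i}>\sigma$.

For fixed polynomials, $Y$ does not depend on the point of $\mathcal{F}$, and $\Delta$ depends on it affinely. Suppose the theorem holds for the data attached to each of the finitely many vertices. Then general diagonal polynomials are semistable at all vertices simultaneously, and Lemma \ref{lem-interp} gives the theorem for the original data. We may therefore assume that the flow $p$ is a vertex.

By Lemma \ref{lem-vertex} there are $i,j$ with $p_{ij}=a_{i}-\sigma>0$. Delete $i$ from $V$, replace $b_{j}$ by
$$b'=b_{j}+(a_{i}-\sigma)\leq d_{j},$$
and move $j$ to $J_{1}$ if it was in $J_{0}$. The remaining entries of $p$ form a flow for the new data. By induction there are diagonal polynomials $f'_{l}$, independent of $x_{i}$, for which the new pair is semistable of slope $\sigma$. Put
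$$f_{j}=x_{i}^{d_{j}/a_{i}}+f'_{j},\qquad f_{l}=f'_{l}\quad(l\neq j).$$
If $j\in J_{0}$, then $b'=a_{i}<d_{j}$ and Lemma \ref{lem-add}(1) applies. If $j\in J_{1}$, Lemma \ref{lem-add}(2) applies. In both cases \eqref{eq:pair} is semistable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
Take $J_{0}=\{1,\cdots,k\}$ and $J_{1}=\emptyset$. By the choice of $\sigma$ we have $\sum_{i}(a_{i}-\sigma)=\sum_{j}(d_{j}-\sigma)$. Assume \eqref{eq:lich} and \eqref{eq:hall}. Each $d_{j}$ is a proper multiple of a weight, so $d_{j}>\sigma$. By the max-flow min-cut theorem, \eqref{eq:hall} is exactly the condition for a flow to exist. Theorem \ref{thm-flow} now gives both semistability statements.

Conversely, let $Y$ be a semistable cone with diagonal equations $f_{j}$. They have no linear terms, so $x_{i}\not\equiv0$ on $Y$. Let $E$ be a component of $\{x_{i}=0\}$ in the quotient pair, and let $q\geq1$ be its orbifold order. Then $A(\ord_{E})=1/q$, and $\frac1qE$ is contained in an effective divisor of class $\mathcal{O}(a_{i})$. Hence $S(\ord_{E})\geq1/(q(n+1)a_{i})$, and (K1) gives \eqref{eq:lich}. In particular $d_{j}>\sigma$.

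Now consider the family $\{f_{j}(x)=\lambda t_{j}\}\subset\C^{m}\times\C^{k}$ with boundary $\sum_{j}(1-\frac{\sigma}{d_{j}})\dv t_{j}$. The fiber over $\lambda=0$ is semistable by Lemma \ref{lem-product}. By Lemma \ref{lem-open}, so is the general fiber, which is
$$\Big(\C^{m},\ \sum_{j}\big(1-\tfrac{\sigma}{d_{j}}\big)\dv f_{j}\Big).$$
Let $v_{\epsilon}$ be the monomial valuation with weights $(1+\epsilon)a_{i}$ for $i\in N(J)$ and $a_{i}$ otherwise, where $\epsilon>0$. Then $v_{\epsilon}(f_{j})\geq d_{j}$ for all $j$, and $v_{\epsilon}(f_{j})=(1+\epsilon)d_{j}$ for $j\in J$. With $Q=\sum_{i\in N(J)}a_{i}-\sum_{j\in J}(d_{j}-\sigma)$ we obtain
$$1\leq\frac{\nvol(v_{\epsilon})}{\nvol(\wt)}\leq\Big(1+\frac{\epsilon Q}{m\sigma}\Big)^{m}(1+\epsilon)^{-|N(J)|}.$$
Letting $\epsilon\to0$ gives $Q\geq\sigma|N(J)|$, which is \eqref{eq:hall}.
\end{proof}

\section{K-stability}\label{sec-stable}

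In this section we prove Theorem \ref{mainthm}. Part (1) is the case of part (2) in which all weights equal one.

We first check the last sentence of the theorem. If $X$ is smooth and $l$ weights are divisible by $q>1$, then at least $l$ degrees are divisible by $q$. Otherwise $X$ would meet the corresponding coordinate subspace, where the action is not free. Suppose that any two weights are coprime or one divides the other. The weights divisible by $q$ then form a chain under divisibility, and the $l$-th largest of them divides at least $l$ degrees. So $\iota_{q}$ can be chosen successively, starting from the largest weight.

From now on we assume the hypotheses of part (2). Let $\varphi$ be Euler's function.

\begin{lemma}\label{lem-arith}
For each $\sigma\in[0,1]$ there are numbers $p_{ij}\geq0$, defined for $a_{i}>1$ and vanishing unless $a_{i}\mid d_{j}$, such that
$$\sum_{j}p_{ij}=a_{i}-\sigma,\qquad\sum_{a_{i}>1}p_{ij}\leq d_{j}-\sigma-1.$$
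Moreover $I\leq n-1$.
\end{lemma}
\begin{proof}
Let $\mathrm{M}$ be the M\"obius function, and put $\gamma(q)=\varphi(q)-(1-\sigma)\mathrm{M}(q)$ for $q>1$. Then $\gamma(q)\geq1$, because $\mathrm{M}(2)=-1$ and $\varphi(q)\geq2$ for $q\geq3$. For every integer $a>1$,
$$\sum_{q\mid a,\ q>1}\gamma(q)=(a-1)+(1-\sigma)=a-\sigma.$$
Let $p_{ij}$ be the sum of $\gamma(q)$ over those $q>1$ for which $q\mid a_{i}$ and $\iota_{q}(i)=j$. The first relation follows. For fixed $j$, each $q$ contributes at most once to $\sum_{i}p_{ij}$, since $\iota_{q}$ is injective. A contributing $q$ divides $d_{j}$ and satisfies $q\leq a_{i}<d_{j}$. Hence
$$\sum_{a_{i}>1}p_{ij}\leq d_{j}-\sigma-\gamma(d_{j}),$$
which gives the second relation. Taking $\sigma=1$ and summing over $j$, we get
$$I=n+1+\sum_{i}(a_{i}-1)-\sum_{j}(d_{j}-1)\leq n+1-\sum_{j}\varphi(d_{j}).$$
The last sum is at least $2$ unless $k=1$ and $d_{1}=2$. In that case (H) forces all weights to be one, and $X$ is a quadric.
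\end{proof}

In particular $n\geq2$. We argue by induction on $I$. By Pizzato-Sano-Tasin \cite[Theorem 1.2]{PST}, a smooth Fano weighted complete intersection has a variable of weight one, and a general member of $|\mathcal{O}_{X}(1)|$ is smooth. In ordinary projective space this is Bertini's theorem. Call such a variable $y$. Order the degrees so that $d:=d_{1}$ is the largest. Take general polynomials $f_{1},\cdots,f_{k}$ in the other $m-1$ variables, and set
$$X'=\{f_{2}=\cdots=f_{k}=0\},\qquad D=X'\cap\{f_{1}=0\},\qquad L=\mathcal{O}(1).$$
Then $D$ is smooth, satisfies (H), and has index $I-1$. If $I\geq2$, the induction hypothesis and (K1) give
\begin{equation}\label{eq:ind}
\delta(D,L)>I-1.
\end{equation}

The variety $X'$ has dimension $n$ and is smooth near $D$. Its points with nontrivial isotropy form a closed set which misses the ample divisor $D$, and so they are finite in number. Thus there is no orbifold divisor, and $-K_{X'}\sim_{\Q}(I-1+d)L$ once $X'$ is known to be normal.

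\begin{lemma}\label{lem-nbhd}
The pair $(X',cD)$ is a K-semistable log Fano pair for all rational $c$ near $c_{0}=1-\frac1d$.
\end{lemma}
\begin{proof}
We apply Theorem \ref{thm-flow} to the variables other than $y$, with
$$J_{1}=\{1\},\qquad J_{0}=\{2,\cdots,k\},\qquad b_{1}=b=1\pm\epsilon,\qquad\sigma=\frac{I-1+b}{n+1}.$$
Since $1\leq I\leq n-1$, for small rational $\epsilon>0$ we have $0<\sigma<1$ and $\sigma\leq b\leq1+\sigma$. Lemma \ref{lem-arith} defines $p_{ij}$ for $a_{i}>1$, with $\sum_{a_{i}>1}p_{ij}\leq d_{j}-b_{j}$ for every $j$. By the choice of $\sigma$, the sums $\sum_{i}(a_{i}-\sigma)$ and $\sum_{j}(d_{j}-b_{j})$ agree. A weight equal to one divides every degree, so the remaining variables complete $(p_{ij})$ to a flow. Hence the pair is K-semistable for $c=1-(1\pm\epsilon)/d$. Lemma \ref{lem-interp} covers the values in between.
\end{proof}

To obtain a strict inequality we restrict to $D$. Below, $A$ denotes $A_{X'}$ and $S$ is computed on $(X',L)$.

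\begin{lemma}\label{lem-adjunction}
If $v$ is a divisorial valuation on $X'$ with $v(D)>0$, then
\begin{equation}\label{eq:az}
(n+1)S(v)\leq\frac{v(D)}{d}+\frac{n\,(A(v)-v(D))}{\delta(D,L)}.
\end{equation}
\end{lemma}
\begin{proof}
For sufficiently divisible $p$, choose a basis $s_{1},\cdots,s_{h}$ of $H^{0}(X',pL)$ compatible with the filtrations of both $v$ and $\ord_{D}$. Write
$$B_{p}=\frac{1}{ph}\sum_{i}\dv s_{i}=\tau_{p}D+\Gamma_{p},\qquad D\not\subset\operatorname{Supp}\Gamma_{p}.$$
By \cite{BJ}, $v(B_{p})\to S(v)$. The cones over $X'$ and $D$ are normal, so the graded pieces of the filtration by $\ord_{D}$ are the spaces $H^{0}(D,(p-ld)L)$, $l\geq0$. Let $h_{l}$ be their dimensions. Then
$$\Gamma_{p}|_{D}=\sum_{l}\frac{(p-ld)h_{l}}{ph}\,G_{l},$$
where $G_{l}\sim_{\Q}L|_{D}$ is a basis type divisor of level $p-ld$. The coefficients have sum $1-d\tau_{p}$. By Riemann-Roch on $D$ this sum tends to $\frac{n}{n+1}$, and the terms of bounded level contribute $o(1)$.

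The infimum of the log canonical thresholds of basis type divisors of a given level is positive, and it tends to $\delta(D,L)$ as the level grows \cite{BJ}. The reciprocal of the threshold is subadditive. Hence, for any $\lambda<\frac{n+1}{n}\delta(D,L)$, the pair $(D,\lambda\Gamma_{p}|_{D})$ is log canonical when $p$ is large. By inversion of adjunction, $(X',D+\lambda\Gamma_{p})$ is log canonical near $D$. The center of $v$ lies in $D$, so
$$v(B_{p})\leq\tau_{p}v(D)+\frac{A(v)-v(D)}{\lambda}.$$
Let $p\to\infty$, and then let $\lambda$ increase to its bound.
\end{proof}

\begin{proposition}\label{prop-pair}
The pair $(X',c_{0}D)$ is K-stable.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{lem-nbhd} and (K1), there is a divisorial valuation $v$ for which the affine function
$$\Phi_{cD}(v)=A(v)-c\,v(D)-(I-1+d-cd)S(v)$$
vanishes at $c_{0}$ and is nonnegative near $c_{0}$. So it vanishes identically. This means that
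\begin{equation}\label{eq:equal}
v(D)=dS(v)>0,\qquad A(v)-v(D)=(I-1)S(v).
\end{equation}
Substituting in \eqref{eq:az} gives $\delta(D,L)\leq I-1$. For $I=1$ this is impossible because $\delta(D,L)>0$, and for $I\geq2$ it contradicts \eqref{eq:ind}.
\end{proof}

Now consider the special member of our family
$$X_{0}=\{y^{d}+f_{1}=f_{2}=\cdots=f_{k}=0\}\subset\PP(a_{1},\cdots,a_{m}).$$
It is a cyclic cover of $X'$ of degree $d$, and in codimension one it is ramified exactly over $D$. By Proposition \ref{prop-pair} and (K3), $X_{0}$ is a K-polystable Fano variety. In the weighted case it may be singular, so we check its automorphisms directly.

\begin{lemma}\label{lem-aut}
The automorphism group of $X_{0}$ is finite.
\end{lemma}
\begin{proof}
If $d=2$, all degrees equal two and all weights equal one. Then $X_{0}$ is a smooth Fano intersection of at least two quadrics, and its automorphism group is finite \cite{Be}.

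Let $d\geq3$, and let $\mathfrak{g}$ be the Lie algebra of the automorphism group. Let $\theta$ be the deck transformation $y\mapsto\zeta y$, where $\zeta=e^{2\pi\sqrt{-1}/d}$. Write $\mathfrak{g}=\bigoplus_{w\in\mathbb{Z}/d}\mathfrak{g}_{w}$, where $\theta^{*}=\zeta^{w}$ on $\mathfrak{g}_{w}$. The centralizer of $\theta$ acts on the K-stable pair $(X',c_{0}D)$ with finite kernel, so $\mathfrak{g}_{0}=0$ by (K2).

The automorphism group is reductive, and it acts faithfully on $W=H^{0}(X_{0},-pK_{X_{0}})$ for a suitable $p$. The form $\operatorname{tr}_{W}(\xi\eta)$ is definite on a compact real form of $\mathfrak{g}$, and hence nondegenerate on $\mathfrak{g}$. It is $\theta$-invariant, so it pairs $\mathfrak{g}_{w}$ perfectly with $\mathfrak{g}_{-w}$.

Let $1\leq w\leq d-2$ and $\xi\in\mathfrak{g}_{w}$. Near a point of the ramification divisor, take coordinates $(y,z_{1},\cdots,z_{n-1})$ in which $\theta$ fixes the $z_{i}$. Then
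$$\xi=y^{w+1}u_{0}\frac{\partial}{\partial y}+y^{w}\sum_{i}u_{i}\frac{\partial}{\partial z_{i}}$$
with holomorphic $u_{i}$. So $\xi$ strictly raises the vanishing order of sections along $\{y=0\}$, and it is nilpotent on $W$. Every $\eta\in\mathfrak{g}_{-w}$ commutes with $\xi$, because $\mathfrak{g}_{0}=0$. Thus $\operatorname{tr}_{W}(\xi\eta)=0$, and it follows that $\mathfrak{g}_{w}=\mathfrak{g}_{-w}=0$. Since $d\geq3$, these cases cover all nonzero residues.
\end{proof}

By (K2), $X_{0}$ is K-stable. It misses the points of $\PP(a_{1},\cdots,a_{m})$ with nontrivial isotropy, since these lie in $\{y=0\}$ and $X_{0}\cap\{y=0\}=D$. The nearby complete intersections therefore form a flat Gorenstein family, and its general member is K-stable by (K2). This completes the induction. Together with (K4), it proves Theorem \ref{mainthm}.

\section{Proof of Theorem \ref{thm-conic}}

Put $\Delta_{\beta}=\sum_{r}(1-\beta_{r})D_{r}$. For $v=\ord_{D_{r}}$ we have $A_{X,\Delta_{\beta}}(v)=\beta_{r}$ and $S(v)=1/((n+1)e_{r})$. So \eqref{eq:angles} is necessary by (K1).

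For the converse, regard $\mu$ as an affine function of $\beta$ and consider the rational polytope
$$\mathcal{Q}=\{\beta\in[0,1]^{s}:0\leq\mu\leq(n+1)\beta_{r}e_{r}\ \text{for all }r\}.$$
For each $v$, the function $\beta\mapsto\Phi_{\Delta_{\beta}}(v)$ is affine. So it suffices to prove that it is nonnegative at the vertices of $\mathcal{Q}$. One general choice of $X$ and the $D_{r}$ then works for all angles.

At a vertex with $\mu=0$, the function is the log discrepancy of a simple normal crossing pair with coefficients at most one, and so it is nonnegative. At a vertex with $\mu>0$, put $\sigma=\mu/(n+1)\leq1$ and $b_{r}=\beta_{r}e_{r}\in[\sigma,e_{r}]$. We put the equations of $X$ in $J_{0}$ and the divisors $D_{r}$ in $J_{1}$. All weights equal one, and
$$(n+k+1)(1-\sigma)=\sum_{j}(d_{j}-\sigma)+\sum_{r}(e_{r}-b_{r}),$$
so a flow exists. Theorem \ref{thm-flow} gives K-semistability at this vertex. This argument also applies to $\PP^{n}$ and to quadrics.

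Finally, suppose that the inequalities \eqref{eq:angles} are strict and that $X$ is as in Theorem \ref{mainthm}(1). For small $\epsilon>0$, the boundary $(1+\epsilon)\Delta_{\beta}$ still corresponds to a point of $\mathcal{Q}$. Since $X$ is K-stable,
$$\Phi_{\Delta_{\beta}}(v)=\frac{\epsilon}{1+\epsilon}\Phi_{0}(v)+\frac{1}{1+\epsilon}\Phi_{(1+\epsilon)\Delta_{\beta}}(v)>0$$
for all $v$. The pair is K-stable by (K1), and (K4) gives the metric. This proves Theorem \ref{thm-conic}.

Angles of the form $2\pi/l$ give orbifold metrics, so we obtain the following application.

\begin{corollary}
Suppose that $e=\operatorname{lcm}(a_{1},\cdots,a_{m})$ divides every $d_{j}$, that $\prod_{j}(d_{j}/e)\geq3$, and that $0<I<(n+1)\min_{i}a_{i}$. If $g_{j}$ are general forms of degree $d_{j}/e$, then
$$Y=\{g_{j}(x_{1}^{e/a_{1}},\cdots,x_{m}^{e/a_{m}})=0,\ j=1,\cdots,k\}$$
has an isolated singularity, and its link carries a Sasaki-Einstein metric.
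\end{corollary}
\begin{proof}
The variety $Z=\{g_{j}=0\}\subset\PP^{m-1}$ is Fano, because $m\geq\sum_{i}a_{i}/e>\sum_{j}d_{j}/e$. After discarding the linear equations, it is a general complete intersection as in Theorem \ref{mainthm}(1). The coordinate hyperplanes cut out general hyperplane sections $H_{i}$, which cross normally. Hence $Y$ is smooth away from the vertex.

With $\beta_{i}=a_{i}/e$ we have $\mu=I/e$, and the inequalities \eqref{eq:angles} are strict. So $(Z,\sum_{i}(1-\beta_{i})H_{i})$ has a \ka-Einstein orbifold metric. Its pull-back is a \ka-Einstein orbifold metric on $(Y\setminus\{o\})/\C^{*}$, and this gives the Sasaki-Einstein metric \cite{BG}.
\end{proof}

\section{Further discussions}

Our results concern general members. The proof uses a different specialization of the equations at each vertex of $\mathcal{F}$, and it does not identify the K-stable locus. In particular it does not decide whether every smooth Fano hypersurface of degree at least three is K-stable, which is another problem in \cite{XZ2}.

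We also do not know whether (H) can be removed from Theorem \ref{mainthm}(2). Consider the smooth Fano family
$$X_{16,21,25,30}\subset\PP(1^{M},6,10,15),\qquad M\geq62,$$
an example of the kind that arises in the study of nef partitions \cite{Ov}. It does not satisfy (H). For the three degrees $16,21,25$, inequality \eqref{eq:hall} reads $\sigma\geq\frac12$. By Theorem \ref{thm-criterion}, no diagonal member is K-semistable when $\sigma<\frac12$. To treat such families one would need a version of Lemma \ref{lem-add} for monomials in several variables.

\end{document}
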